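\documentclass{article}

\usepackage[totalheight=21 true cm, totalwidth=15.2 true cm]{geometry}
\usepackage[all]{xy}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\LIFT}{\operatorname{LIFT}}
\newcommand{\id}{\operatorname{id}}
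\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\R}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}

\title{Proalgebraic Completions and Finite Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the complex proalgebraic completion of a finitely generated group is determined by its profinite completion. Thus finitely generated groups with the same finite quotients have tensor equivalent categories of complex representations. Grothendieck proved this when the isomorphism of profinite completions is induced by a homomorphism of the groups. Our proof treats categories of representations as many-sorted first order structures. We also determine the algebraically closed fields that can replace $\C$: they are the fields of infinite transcendence degree and the algebraic closures of finite fields. In particular, the statement fails over $\overline{\mathbb{Q}}$. The positive result is extended to homotopy types.
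\end{abstract}

\section*{Introduction}

The point of departure for this paper is a theorem of A. Grothendieck from 1970. A finitely generated group $\Gamma$ has a profinite completion $\widehat{\Gamma}$, which records its finite quotients. For every algebraically closed field $k$ it also has a proalgebraic completion $\Gamma^\alg_k$ (\cite{HM57}, \cite{BLMM02}), which records its finite dimensional representations and their tensor products. The first group is merely the group of connected components of the second. Nevertheless, it follows from \cite[Th\'eor\`eme 1.2]{Gro70} that, for a homomorphism $u\colon\Gamma\to\Delta$ of finitely generated groups, the upper arrow in
$$
\xymatrix{
\Gamma^\alg_k \ar[r]^{u^\alg} \ar[d] & \Delta^\alg_k \ar[d] \\
\widehat{\Gamma} \ar[r]^{\widehat{u}} & \widehat{\Delta}
}
$$
is an isomorphism as soon as the lower arrow is. This can happen without $u$ being an isomorphism, even for finitely presented residually finite groups (\cite{BG04}; see \cite{JZL25} for a recent account).

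Grothendieck's theorem needs the homomorphism $u$. Many of the basic pairs of groups with isomorphic profinite completions do not come with one. Examples are the fundamental groups of Serre's conjugate varieties (\cite{Ser64}) and the arithmetic groups in \cite{Aka12}. This leaves the question whether an abstract isomorphism suffices. \emph{Is $\Gamma^\alg_k$ determined by the finite quotients of $\Gamma$?} As far as we know, it has not been answered before.

We give a complete answer (Theorem \ref{theo: classification}): it is yes if $k$ has infinite transcendence degree or is the algebraic closure of a finite field, and it is no for every other algebraically closed field. Over $\C$ more is true. All continuous homomorphisms $\widehat{\Gamma}\to\widehat{\Delta}$ can be lifted, functorially, to morphisms $\Gamma^\alg_\C\to\Delta^\alg_\C$ (Theorem \ref{theo: lift}). It follows that the \'etale fundamental group of a smooth complex variety determines its tensor category of regular singular connections, and that the profinite homotopy type of a finite complex determines its proalgebraic homotopy type.

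The key idea is due to A. Pillay and M. Wibmer (\cite{PW21}): a proalgebraic group becomes a first order object when it is replaced by its category of representations, with the objects distributed over sorts according to their dimension. For a finitely generated group, this structure is defined by the same formulas over every field. The existence of a lift is therefore the consistency of a first order theory. Over $\Fp$ the lift exists for a trivial reason, and the compactness theorem transports it to characteristic zero. In this language the positive half of the answer has a short proof.

Compactness gives no control over fields of finite transcendence degree. Over such a field the two structures are still elementarily equivalent (Theorem \ref{theo: elementary}), but one of them may realize a type that the other omits. The longest part of the paper constructs two residually finite groups for which this happens.

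\medskip

The closest earlier results come from the study of profinite rigidity. An isomorphism $\widehat{\Gamma}\simeq\widehat{\Delta}$ matches the bounded representations over $\overline{\mathbb{Q}}_p$ for each prime $p$, and this is used in \cite{BMRS20}, \cite{Spi19} and \cite{Liu23} to transfer particular complex representations from one group to the other. However, no identification of $\C$ with $\overline{\mathbb{Q}}_p$ makes all representations bounded, already for $\Gamma=\Z$. More recently, A. Suciu (\cite{Suc26}) asked which topological invariants of a variety are determined by its \'etale fundamental group, and studied this question for cohomology jump loci and lower central series quotients. By our result, every invariant of the tensor category of complex local systems is determined in this way. Linearity and the K\"ahler property are not determined by the profinite completion (\cite{Jan26}, \cite{DHZ26}), so they are not determined by the complex proalgebraic completion either.

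Several of our tools have a history. Ultraproducts of finite fields serve as coefficient fields in \cite{Tom04}, and ultraproducts of tensor categories over varying characteristic are used in \cite{Har16}. Our counterexamples combine the groups of B. H. Neumann (\cite{Neu37}) with the method of producing groups with the same finite quotients from locally isomorphic modules (\cite{Pic74}). The construction imposes infinitely many relations, and we do not know whether there are finitely presented counterexamples.

\medskip

Here is a plan of the paper. In the first section we review proalgebraic completions and describe the first order structures that we attach to them. In the second section we write down the theory $\LIFT$, construct its models and derive the positive results. The third section contains the counterexamples and the classification of fields. The final section deals with homotopy types.

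\section{Proalgebraic completions}

This section collects the properties of proalgebraic completions that we need. We then introduce a version, with bases, of the structures in \cite{PW21} and show that it is uniformly definable for a finitely generated group.

\medskip

\noindent {\bf \large Notation and Conventions:}

\medskip

The letter $k$ stands for an algebraically closed field, and transcendence degrees are taken over the prime field. Proalgebraic groups are affine group schemes over $k$, and algebraic groups are those of finite type. Representations are finite dimensional. We write $\Alt(n)$ for the alternating group, and $\Gamma$ and $\Delta$ always denote finitely generated groups.

\subsection{Recollection}

The \emph{proalgebraic completion} $\Gamma^\alg_k$ is the proalgebraic group associated with the neutral tannakian category of representations of $\Gamma$ over $k$ and its forgetful functor (\cite[Theorem 2.11]{DM82}). So $\Gamma$ and $\Gamma^\alg_k$ have the same representations. We will use the following standard consequences.

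\begin{enumerate}
\item For an algebraic group $G$ we have $\Hom(\Gamma^\alg_k,G)=\Hom(\Gamma,G(k))$. The image of a morphism $\Gamma^\alg_k\to G$ is the Zariski closure of the image of $\Gamma$.
\item For a representation $U$, the space $\Ext^1(k,U)$, computed in $\Rep(\Gamma^\alg_k)$, is $H^1(\Gamma,U)$.
\item The group of connected components $\pi_0(\Gamma^\alg_k)$ is $\widehat{\Gamma}$. This is (i) for finite constant groups.
\end{enumerate}

By (iii), $\Gamma^\alg_k$ always determines $\widehat{\Gamma}$. For one kind of field the converse is obvious.

\begin{ex} \label{ex: Fp}
A representation of $\Gamma$ over $\Fp$ has finite image, because the matrices of the generators have entries in a finite field. It therefore extends uniquely to a continuous representation of $\widehat{\Gamma}$. So $\Gamma^\alg_{\Fp}$ is the profinite group scheme $\widehat{\Gamma}$.
\end{ex}

\subsection{Representations as first order structures}

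In \cite{PW21} the objects of the structure are representations up to isomorphism, and a tensor skeleton has to be chosen. Since we want functoriality, we work with matrix representations instead.

\begin{defi}
Let $G$ be a proalgebraic group over $k$. The many-sorted structure $\R(G)$ has a field sort $k$, with the language of rings, and for every $n\geq 1$ a sort $\R_n(G)=\Hom(G,\Gl_n)$. It is equipped with
\begin{itemize}
\item a constant $1\in\R_1(G)$, the trivial representation;
\item functions $\otimes\colon\R_m(G)\times\R_n(G)\to\R_{mn}(G)$, the Kronecker products;
\item relations $I\subseteq \R_m(G)\times\R_n(G)\times k^{n\times m}$, where $I(\rho,\rho',T)$ means that the matrix $T$ is a morphism from $\rho$ to $\rho'$.
\end{itemize}
A \emph{$k$-homomorphism} $\R(H)\to\R(G)$ is a family of maps $\R_n(H)\to\R_n(G)$ that, together with the identity on $k$, preserves $1$, $\otimes$ and $I$.
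\end{defi}

\begin{lemma} \label{lemma: tannaka}
Sending $f\colon G\to H$ to $\rho\mapsto\rho\circ f$ is a bijection from the morphisms $G\to H$ to the $k$-homomorphisms $\R(H)\to\R(G)$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a $k$-homomorphism and $V$ a nonzero representation of $H$. A basis of $V$ yields an element $\rho\in\R_n(H)$, and we let $G$ act on $V$ through $\Phi(\rho)$ in the same basis. A change of basis is a morphism of matrix representations, so this action does not depend on the basis. As $\Phi$ preserves $I$, every $H$-linear map is $G$-linear. As $\Phi$ preserves $\otimes$ and $1$, we obtain a tensor functor $\Rep(H)\to\Rep(G)$ that commutes with the forgetful functors. By \cite[Corollary 2.9]{DM82}, such a functor is the restriction along a unique morphism $G\to H$.
\end{proof}

We abbreviate $\R(\Gamma^\alg_k)$ to $\R(\Gamma,k)$. Fix generators $\gamma_1,\ldots,\gamma_r$ of $\Gamma$ and identify $\rho\in\R_n(\Gamma,k)$ with the tuple $(\rho(\gamma_1),\ldots,\rho(\gamma_r))\in k^{rn^2}$.

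\begin{lemma} \label{lemma: definable}
The sorts, the constant, the functions and the relations of $\R(\Gamma,k)$ are defined in $k$ by formulas in the language of rings that have no parameters and do not depend on $k$.
\end{lemma}
\begin{proof}
Each relation between the generators imposes polynomial equations with integer coefficients on $\Gl_n^r$. The coordinate ring of $\Gl_n^r$ over $\Z$ is noetherian, so finitely many of these equations imply all the others, over every field. This takes care of the sorts. The Kronecker product is computed generator by generator, and $I(\rho,\rho',T)$ says that $T\rho(\gamma_i)=\rho'(\gamma_i)T$ for $i=1,\ldots,r$.
\end{proof}

\section{$\LIFT$: Lifts of profinite homomorphisms as first order structures}

In this section we lift continuous homomorphisms between profinite completions to the proalgebraic completions. We fix a small category $\mathcal{C}$ whose objects are finitely generated groups, each with a chosen finite list of generators. The morphisms from $\Gamma$ to $\Delta$ are some of the continuous homomorphisms $\widehat{\Gamma}\to\widehat{\Delta}$, with their usual composition.

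\subsection{The language and the axioms}

Let $\phi\colon\widehat{\Gamma}\to\widehat{\Delta}$ be a morphism of $\mathcal{C}$, where $\Gamma$ has $r$ and $\Delta$ has $r'$ chosen generators. For every such $\phi$ and every $n\geq1$ we add to the language of rings a tuple of function symbols, to be interpreted as a map
$$\Phi_{\phi,n}\colon k^{r'n^2}\to k^{rn^2}.$$
The theory $\LIFT$ in this language says the following.

\renewcommand{\labelenumi}{{\rm (\arabic{enumi})}}
\begin{enumerate}
\item The underlying ring $k$ is an algebraically closed field.
\item For every $\phi\colon\widehat{\Gamma}\to\widehat{\Delta}$ in $\mathcal{C}$, the maps $\Phi_{\phi,n}$ restrict to a $k$-homomorphism $\Phi_\phi\colon\R(\Delta,k)\to\R(\Gamma,k)$.
\item For composable morphisms, $\Phi_{\psi\phi}=\Phi_\phi\circ\Phi_\psi$.
\item If $\phi=\widehat{u}$ for a homomorphism $u\colon\Gamma\to\Delta$, then $\Phi_\phi(\rho)=\rho\circ u$ for all $\rho$.
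\item If $q\colon\widehat{\Delta}\to Q$ is a finite continuous quotient and $\lambda$ is the regular representation of $Q$ by permutation matrices, then $\Phi_\phi(\lambda q|_\Delta)=\lambda q\phi|_\Gamma$.
\end{enumerate}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

By Lemma \ref{lemma: definable}, (2) and (3) are sets of first order sentences. So is (4), since $u$ sends each generator of $\Gamma$ to a fixed word in the generators of $\Delta$. An instance of (5) prescribes the value of $\Phi_{\phi,n}$ at one tuple of zeros and ones.

\subsection{Models of $\LIFT$}

\begin{prop} \label{prop: models}
Let $k$ be an algebraically closed field of infinite transcendence degree. If $\mathcal{C}$ has at most $|k|$ morphisms, then $k$ can be expanded to a model of $\LIFT$.
\end{prop}
\begin{proof}
We first expand $\Fp$. A representation $\rho\in\R_n(\Delta,\Fp)$ has a unique continuous extension $\widehat{\rho}$ to $\widehat{\Delta}$ (Example \ref{ex: Fp}). We set $\Phi_{\phi,n}(\rho)=\widehat{\rho}\phi|_\Gamma$ and let $\Phi_{\phi,n}$ be zero on all other tuples. A matrix that intertwines $\rho$ and $\rho'$ also intertwines $\widehat{\rho}$ and $\widehat{\rho'}$, and the extension commutes with Kronecker products. So (2) holds. The continuous extension of $\Phi_{\phi,n}(\rho)$ is $\widehat{\rho}\phi$, which gives (3). Axioms (4) and (5) hold by definition.

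Thus $\LIFT$ has models in every positive characteristic and, by compactness, also in characteristic zero. Add to $\LIFT$ the axioms for the characteristic of $k$, together with $|k|$ new constants and axioms saying that they are algebraically independent. The resulting theory is finitely satisfiable, because a nonzero polynomial does not vanish identically on an infinite field. Its language has cardinality $|k|$, so it has a model of cardinality $|k|$. The underlying field is algebraically closed, of the same characteristic as $k$ and of transcendence degree $|k|$. The transcendence degree of $k$ is infinite and hence also equal to $|k|$. So the two fields are isomorphic.
\end{proof}

\begin{theo} \label{theo: lift}
Let $k$ be an algebraically closed field of infinite transcendence degree and assume that $\mathcal{C}$ has at most $|k|$ morphisms. Then one can assign to every morphism $\phi\colon\widehat{\Gamma}\to\widehat{\Delta}$ of $\mathcal{C}$ a morphism $\phi^\alg\colon\Gamma^\alg_k\to\Delta^\alg_k$ such that
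\begin{enumerate}
\item $(\psi\phi)^\alg=\psi^\alg\phi^\alg$;
\item $\phi^\alg=u^\alg$ if $\phi=\widehat{u}$ for a homomorphism $u\colon\Gamma\to\Delta$; in particular $\id^\alg=\id$;
\item $\phi^\alg$ induces $\phi$ on the groups of connected components.
\end{enumerate}
\end{theo}
\begin{proof}
Expand $k$ to a model of $\LIFT$ and let $\phi^\alg$ correspond to $\Phi_\phi$ under Lemma \ref{lemma: tannaka}. Then (i) and (ii) follow from axioms (3) and (4). Since $\lambda$ is faithful, axiom (5) shows that $q\circ\pi_0(\phi^\alg)=q\circ\phi$ for every finite continuous quotient $q$ of $\widehat{\Delta}$. This proves (iii).
\end{proof}

There are $2^{\aleph_0}$ finitely generated groups up to isomorphism, and at most $2^{\aleph_0}$ continuous homomorphisms between any two of their profinite completions. So for $k=\C$ the category $\mathcal{C}$ may contain all of them at once.

\begin{cor} \label{cor: main}
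Let $k$ be an algebraically closed field of infinite transcendence degree. Then $\Gamma^\alg_k\simeq\Delta^\alg_k$ if and only if $\widehat{\Gamma}\simeq\widehat{\Delta}$.
\end{cor}
\begin{proof}
Given an isomorphism $\phi\colon\widehat{\Gamma}\to\widehat{\Delta}$, apply Theorem \ref{theo: lift} to the countable category generated by $\phi$ and $\phi^{-1}$. For the converse, pass to the groups of connected components.
\end{proof}

\begin{rem}
Over $\C$ the construction can be made more concrete. For a nonprincipal ultrafilter on the primes, the ultraproduct of the fields $\Fp$ is isomorphic to $\C$. By Lemma \ref{lemma: definable}, $\R(\Gamma,\C)$ is then the ultraproduct of the structures $\R(\Gamma,\Fp)$, each of which depends only on $\widehat{\Gamma}$. Finite generation is essential here: the groups $\mathbb{Q}$ and $1$ have the same profinite completion but not the same representations.
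\end{rem}

\begin{cor} \label{cor: representations}
Assume that $\widehat{\Gamma}\simeq\widehat{\Delta}$. Then, for the complex algebraic groups $G$, there are bijections
$$\Hom(\Gamma,G(\C))\to\Hom(\Delta,G(\C))$$
that are natural in $G$. They commute with conjugation and preserve the Zariski closure of the image, the first cohomology with coefficients in any representation of $G$, and the completed local rings of the representation schemes.
\end{cor}
\begin{proof}
An isomorphism $\Gamma^\alg_\C\simeq\Delta^\alg_\C$ yields the bijections, and only the last claim requires an argument. For a finite dimensional local $\C$-algebra $B$, the group $G(B)$ is the group of complex points of a Weil restriction of $G$, which is an algebraic group depending functorially on $B$. By naturality, corresponding representations have isomorphic deformation functors. These functors are prorepresented by the completed local rings.
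\end{proof}

\begin{cor}
Two smooth connected complex varieties have tensor equivalent categories of regular singular connections if and only if their \'etale fundamental groups are isomorphic.
\end{cor}
\begin{proof}
The topological fundamental group is finitely generated. Its profinite completion is the \'etale fundamental group, and its representations form a tensor category equivalent to that of the regular singular connections (\cite{Del70}). As $\C$ is algebraically closed, a neutral tannakian category over $\C$ determines its proalgebraic group up to isomorphism. So Corollary \ref{cor: main} applies.
\end{proof}

\begin{cor}
The homomorphism $\Aut(\Gamma^\alg_\C)\to\Aut(\widehat{\Gamma})$ has a section that is compatible with the natural maps from $\Aut(\Gamma)$ to both groups.
\end{cor}
\begin{proof}
Apply Theorem \ref{theo: lift} to the category with the single object $\Gamma$ and with morphisms $\Aut(\widehat{\Gamma})$.
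\end{proof}

\begin{ex}
The bijections of Corollary \ref{cor: representations} cannot in general be continuous if they are to lift a given isomorphism. Let $\Gamma=\Delta=\Z$ and let $\phi$ be multiplication by a unit $\kappa\neq\pm1$ of $\widehat{\Z}$. Then $\phi^\alg$ induces an automorphism of the group $\Hom(\Z,\C^\times)=\C^\times$ that raises every root of unity to the power $\kappa$. No continuous automorphism does this.
\end{ex}

Up to elementary equivalence, no hypothesis on the transcendence degree is needed.

\begin{theo} \label{theo: elementary}
For every algebraically closed field $k$, the structures $\R(\Gamma,k)$ and $\R(\Delta,k)$ are elementarily equivalent if and only if $\widehat{\Gamma}\simeq\widehat{\Delta}$.
\end{theo}
\begin{proof}
Assume $\widehat{\Gamma}\simeq\widehat{\Delta}$ and let $K$ be an algebraically closed extension of $k$ of infinite transcendence degree. The fields $k$ and $K$ are elementarily equivalent. By Lemma \ref{lemma: definable} and Corollary \ref{cor: main},
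$$\R(\Gamma,k)\equiv\R(\Gamma,K)\simeq\R(\Delta,K)\equiv\R(\Delta,k).$$

Conversely, finitely generated groups with the same finite quotients have isomorphic profinite completions (\cite{DFPR82}). So it suffices to express by a sentence that a group $Q$ of order $n$ is a quotient of $\Gamma$. Identify $k^n$ with the algebra of functions on $Q$. Let $\mu$ be the matrix of its multiplication and let $T_q$, for $q\in Q$, be the matrices of the right translations. The conditions $I(\rho\otimes\rho,\rho,\mu)$ and $I(\rho,\rho,T_q)$ for all $q$ say that $\rho\in\R_n$ acts by algebra automorphisms commuting with the right translations. This means that $\rho$ is given by a homomorphism $\Gamma\to Q$. This homomorphism is surjective if and only if every vector $v$ with $I(1,\rho,v)$ is a constant function.
\end{proof}

\section{Fields of finite transcendence degree}

Throughout this section, until the final theorem, $k$ has finite transcendence degree $t$ and is not algebraic over a finite field. We construct groups $\Gamma$ and $\Delta$ with $\widehat{\Gamma}\simeq\widehat{\Delta}$ and $\Gamma^\alg_k\not\simeq\Delta^\alg_k$.

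Both groups will have a family of three-dimensional representations indexed by the points of an affine space. Countably many subvarieties of this space will be marked by the presence of certain extensions. For $\Gamma$ the marks cover all $k$-points. For $\Delta$ we shift an infinite sequence of marked points by one step, so that the first point is left unmarked. Modulo any prime only finitely many of the shifted marks are visible, and there the shift can be realized by a cyclic permutation.

\subsection{Two families of rings}

If $k$ has characteristic zero, let $A=\Z$ and $m=t+1$. If $k$ has characteristic $p$, let $A=\mathbb{F}_p[s]$ and $m=t\geq1$. In both cases we fix an embedding of $A$ into $k$ and set
$$R=A[x_1,\ldots,x_m].$$
A \emph{point} is a ring homomorphism $P\colon R\to k$. By the choice of $m$, no point is injective. For a finitely generated commutative ring $B$ we write $\widehat{B}$ for the limit of its finite quotients. It is the product of the completions $\widehat{B}_\m$ at all maximal ideals, and $B\to\widehat{B}$ is injective.

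We make three choices. First, choose distinct $a_0,a_1,\ldots\in A^m$ such that every nonzero $f\in R$ vanishes at only finitely many $a_j$. This is possible because $R$ is countable and $A$ is an infinite domain. Second, let $(f_i,g_i)_{i\geq0}$ enumerate the pairs of elements of $R$ such that $f_i\neq 0$ and
\begin{equation} \label{eqn: pairs}
f_i(a_j)=0\ \Longrightarrow\ g_i(a_j)=0\qquad\text{for all } j.
\end{equation}
Third, choose nonzero elements $c_0\mid c_1\mid c_2\mid\cdots$ of $A$ such that every prime of $A$ divides some $c_i$, and such that every prime $\pi\nmid c_i$ satisfies:
\begin{itemize}
\item[(a)] $a_0,\ldots,a_{i+1}$ are pairwise distinct modulo $\pi$;
\item[(b)] $\pi$ divides none of the nonzero elements among the $f_l(a_j)$ with $l\leq i$ and $j\leq i+1$.
\end{itemize}
This is possible because, for each $i$, only finitely many primes violate (a) or (b).

We now define $R$-algebras $B_d$ with distinguished units $u_d$, for $d\geq0$. We set $(B_0,u_0)=(R,1)$ and let $(B_d,u_d)_{d\geq1}$ be an enumeration of the following pairs:
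\begin{itemize}
\item[(I)] $(R/(\pi),\,1)$, for $\pi$ a prime of $A$;
\item[(II)] $\big(R[1/(c_ig_i)]/(f_i),\ c_ig_i\big)$, for $i\geq0$;
\item[(III)] $(A[1/c_i],\ c_i)$, for $i\geq0$, with the $R$-algebra structure given by evaluation at $a_i$.
\end{itemize}
Some of these rings may be zero. Each $B_d$ is generated by $u_d^{-1}$ and the image of $R$. The family $(B'_d,u'_d)_{d\geq0}$ is defined in the same way and with the same enumeration, except that in (III) we evaluate at $a_{i+1}$. Let $\iota_d\colon\widehat{R}\to\widehat{B_d}$ and $\iota'_d\colon\widehat{R}\to\widehat{B'_d}$ be the structure maps.

\begin{lemma} \label{lemma: points}
Every point factors through $B_d$ for some $d\geq1$. The point $P_0\colon R\to A\subseteq k$ given by evaluation at $a_0$ does not factor through any $B'_d$ with $d\geq1$.
\end{lemma}
\begin{proof}
A point $P$ that is not injective on $A$ factors through a ring of type (I). Assume that $P$ is injective on $A$. If $P(x)=P(a_j)$ for some $j$, then $P$ factors through a ring of type (III). Otherwise choose $f\neq0$ in the kernel of $P$. For each of the finitely many $j$ with $f(a_j)=0$, choose a coordinate $l$ with $P(x_l-a_{j,l})\neq0$, and let $g$ be the product of these elements $x_l-a_{j,l}$. Then $(f,g)=(f_i,g_i)$ for some $i$, and $P(c_ig_i)\neq0$. So $P$ factors through a ring of type (II).

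For $P_0$, type (I) is excluded because $P_0$ is injective on $A$, type (II) by (\ref{eqn: pairs}), and type (III) because $a_0\neq a_{i+1}$.
\end{proof}

After completion, the difference between the two families disappears.

\begin{lemma} \label{lemma: rings}
There are an automorphism $\alpha$ of $\widehat{R}$ and isomorphisms $\beta_d\colon\widehat{B_d}\to\widehat{B'_d}$ of profinite rings such that $\beta_d\iota_d=\iota'_d\alpha$ and $\beta_d(u_d)=u'_d$ for all $d\geq0$.
\end{lemma}
\begin{proof}
For a prime $\pi$ of $A$, let $\nu=\nu(\pi)$ be the integer such that $\pi\nmid c_i$ if and only if $i<\nu$. By (a), the maximal ideals $\m_{\pi,j}=(\pi,x-a_j)$ with $0\leq j\leq\nu$ are distinct. Let $j'=j+1$ for $j<\nu$ and $j'=0$ for $j=\nu$. The substitution $x\mapsto x+a_j-a_{j'}$ induces an isomorphism of $A$-algebras $\widehat{R}_{\m_{\pi,j}}\to\widehat{R}_{\m_{\pi,j'}}$. Let $\alpha$ be the automorphism of $\widehat{R}=\prod_\m\widehat{R}_\m$ given by these isomorphisms, for all $\pi$ and $j\leq\nu(\pi)$, and by the identity on the remaining factors.

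We take $\beta_0=\alpha$. Since $\alpha$ is $A$-linear, it also induces an automorphism of $\widehat{R}/(\pi)$, and this is $\beta_d$ for type (I).

For type (II), $\widehat{B_d}$ is the product of the rings $\widehat{R}_\m/(f_i)$ over the $\m$ with $f_i\in\m$ and $c_ig_i\notin\m$. Suppose that such an $\m$ equals $\m_{\pi,j}$ with $j\leq\nu(\pi)$. Then $\pi\nmid c_i$, so $i\leq\nu(\pi)-1$. As $\pi$ divides $f_i(a_j)$, condition (b) for the index $\nu(\pi)-1$ gives $f_i(a_j)=0$. By (\ref{eqn: pairs}) we get $g_i\in\m$, a contradiction. So $\alpha$ does not affect these factors and we can take $\beta_d=\id$.

For type (III), both completions are $\prod_{\pi\nmid c_i}\widehat{A}_{\pi}$. The $\pi$-component of $\iota_d$ is the projection to $\widehat{R}_{\m_{\pi,i}}$ followed by evaluation at $a_i$, and similarly for $\iota'_d$ with $i+1$ in place of $i$. Here $i<\nu(\pi)$, so $\alpha$ maps the first of these factors to the second by $h(x)\mapsto h(x+a_i-a_{i+1})$. Therefore $\iota'_d\alpha=\iota_d$ and we can again take $\beta_d=\id$.
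\end{proof}

\subsection{The groups}

Let $Y$ consist of $1,x_1,\ldots,x_m$ and, in positive characteristic, $s$. Let $F$ be the free group on the set of elementary matrices $E_{ij}(y)\in\Sl_3(R)$ with $y\in Y$, and let $\theta\colon F\to\Sl_3(R)$ be the natural map. The rank $r$ of $F$ is finite and greater than one. The identity $[E_{ij}(y),E_{jl}(y')]=E_{il}(yy')$ shows that $\theta(F)$ contains all elementary matrices. So $\theta(F)$ spans $\Mat_3(R)$ additively. Moreover, $\widehat{\theta}\colon\widehat{F}\to\Sl_3(\widehat{R})$ is surjective, because $\Sl_3$ of a finite commutative ring is generated by elementary matrices.

Choose primes $7\leq n_0<n_1<\cdots$ different from the characteristic of $k$. Let $N\leq\prod_d\Alt(n_d)$ be the group generated by
$$\sigma=\big((1\,2\,3)\big)_d\quad\text{and}\quad\tau=\big((1\,2\,\ldots\,n_d)\big)_d.$$
For $l\geq0$, let $H_l\simeq\Alt(n_l)$ consist of the elements of the product that are trivial in the components $d<l$ and equal to one and the same even permutation of $\{1,\ldots,n_l\}$ in all components $d\geq l$. The first part of the next lemma is due to B. H. Neumann (\cite{Neu37}).

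\begin{lemma} \label{lemma: Neumann}
The group $N$ contains every factor $\Alt(n_d)$ and every $H_l$. If $N$ acts on a finite set, or linearly on a finite dimensional $k$-vector space, then $H_l$ acts trivially for all large $l$, and $N$ acts through a virtually cyclic group.
\end{lemma}
\begin{proof}
The commutator of $\sigma$ and $\tau^{n_d-2}\sigma\tau^{2-n_d}$ is nontrivial in the component $d$, where the two $3$-cycles share exactly one point. It is trivial in all later components, where they are disjoint. By induction on $d$, it follows that $N\cap\Alt(n_d)\neq1$. Since $N$ projects onto the simple group $\Alt(n_d)$, we get $\Alt(n_d)\leq N$. Deleting the components $d<l$ from the elements $\tau^i\sigma\tau^{-i}$, $0\leq i\leq n_l-3$, we obtain generators of $H_l$ inside $N$.

For large $l$, the simple group $H_l$ contains an elementary abelian subgroup of large rank and of order invertible in $k$. So it cannot act faithfully on the given set or vector space, and it acts trivially. Then $\sigma$ acts like an element of the finite normal subgroup $\prod_{d<l}\Alt(n_d)$, and the last claim follows.
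\end{proof}

Let $S_d\subseteq\Z^{n_d}$ be the lattice of vectors with coordinate sum zero. As an $\Alt(n_d)$-module it is generated by $v=\varepsilon_1-\varepsilon_2$, where the $\varepsilon_i$ are the standard basis vectors. The representation $S_d\otimes k$ is irreducible. Indeed, a nonzero vector $y$ in it is not constant, because $n_d\neq0$ in $k$. So we may assume $y_1\neq y_2$, and then applying $1-(1\,2)(3\,4)$ followed by $1-(1\,5)(6\,7)$ gives $(y_1-y_2)(\varepsilon_1-\varepsilon_5)$.

We set
$$\Lambda=F\times N\times\Z\qquad\text{and}\qquad M_d=B_d^3\otimes_\Z S_d.$$
The group $\Lambda$ acts on $M_d$: the factor $F$ acts on $B_d^3$ through $\theta$, the factor $N$ acts on $S_d$ through $\Alt(n_d)$, and the generator of $\Z$ acts as multiplication by $u_d$. Note that the image of $F\times\Z$ in $\Mat_3(B_d)$ spans this ring additively. So $M_d$ is generated as a $\Lambda$-module by $w_d=(1,0,0)\otimes v$. Let $M$ be the $\Lambda$-submodule of $\prod_dM_d$ generated by $w=(w_d)_d$. Let $M'_d$ and $M'$ be defined in the same way from the family $(B'_d,u'_d)$. Our groups are
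$$\Gamma=M\rtimes\Lambda\qquad\text{and}\qquad\Delta=M'\rtimes\Lambda.$$
They are finitely generated, since $M$ and $M'$ are cyclic modules. The next lemma, as well as Proposition \ref{prop: marks} below, is stated for $\Gamma$ and holds for $\Delta$ with the same proof.

\begin{lemma} \label{lemma: module}
\begin{enumerate}
\item For every $l$ we have $M=M_0\oplus\cdots\oplus M_{l-1}\oplus M_{\geq l}$, where $M_{\geq l}=M\cap\prod_{d\geq l}M_d$.
\item If the $\Lambda$-module $U$ is finite or a representation over $k$, then for large $l$ every $\Lambda$-homomorphism $M\to U$ vanishes on $M_{\geq l}$.
\item If the commutator subgroup of $N$ acts trivially on a $\Lambda$-module $U$, then $\Hom_\Lambda(M,U)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\xi=1+(1\,2)(3\,4)-(1\,2\,3)-(1\,3\,2)$ of $\Z[\Alt(4)]$ has augmentation zero and satisfies $\xi v=v$. Viewing $\xi$ in the group ring of the factor $\Alt(n_d)\leq N$, we find $\xi w=w_d$. So $M_d\subseteq M$. This proves (i) and shows that $M_{\geq l}$ is generated by $w_{\geq l}=(w_d)_{d\geq l}$.

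Viewing $\xi$ in the group ring of $H_l$, we find $\xi w_{\geq l}=w_{\geq l}$. Hence a homomorphism to a module on which $H_l$ acts trivially vanishes on $M_{\geq l}$. Now (ii) follows from Lemma \ref{lemma: Neumann}. For (iii), take $l=0$ and note that $H_0$ is perfect.
\end{proof}

\subsection{The profinite completions}

\begin{prop} \label{prop: profinite}
The groups $\Gamma$ and $\Delta$ are residually finite, and $\widehat{\Gamma}\simeq\widehat{\Delta}$.
\end{prop}
\begin{proof}
We have $\widehat{\Gamma}=\widehat{M}\rtimes\widehat{\Lambda}$, where $\widehat{M}$ is the limit of the finite $\Lambda$-module quotients of $M$. Every $\Lambda$-submodule of $M_d$ is a $B_d$-submodule. If it has finite index, it therefore contains $JM_d$ for an ideal $J$ of finite index in $B_d$. Conversely, every such $JM_d$ is a $\Lambda$-submodule of finite index. Together with Lemma \ref{lemma: module}, this gives
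$$\widehat{M}=\prod_d\widehat{B_d}^{\,3}\otimes_\Z S_d,$$
and $\widehat{F}$ acts on the factor $d$ through $\iota_d\widehat{\theta}$. In particular, $M\to\widehat{M}$ is injective. As $\Lambda$ is residually finite, so is $\Gamma$. The same applies to $\Delta$.

Let $\alpha$ and $\beta_d$ be as in Lemma \ref{lemma: rings}. Both $\widehat{\theta}$ and $\alpha\widehat{\theta}$ are epimorphisms $\widehat{F}\to\Sl_3(\widehat{R})$. By Gasch\"utz's lemma (\cite[Proposition 2.5.4]{RZ10}), a generating $r$-tuple of a quotient of an $r$-generated profinite group lifts to a generating $r$-tuple. So there is a surjective endomorphism $\widetilde{\alpha}$ of $\widehat{F}$ with $\widehat{\theta}\widetilde{\alpha}=\alpha\widehat{\theta}$. It is an automorphism, because finitely generated profinite groups are hopfian (\cite[Proposition 2.5.2]{RZ10}).

The maps $\beta_d$ define an isomorphism $\beta\colon\widehat{M}\to\widehat{M'}$. For $\gamma\in\widehat{F}$ we have
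$$\beta_d\iota_d\widehat{\theta}(\gamma)=\iota'_d\alpha\widehat{\theta}(\gamma)=\iota'_d\widehat{\theta}(\widetilde{\alpha}(\gamma)).$$
Moreover, $\beta$ commutes with $N$, and it commutes with $\Z$ because $\beta_d(u_d)=u'_d$. Thus $\beta$ and the automorphism $\widetilde{\alpha}\times\id\times\id$ of $\widehat{\Lambda}$ combine to an isomorphism $\widehat{\Gamma}\to\widehat{\Delta}$.
\end{proof}

\subsection{The proalgebraic completions}

To tell the two completions apart, we need a description of the marks that refers only to the proalgebraic group.

\begin{defi}
A representation $V$ of a proalgebraic group $G$ over $k$ is \emph{standard} if it has dimension three and the image of $G$ is $\Sl(V)$. A standard representation $V$ has the \emph{mark} $d$ if there are an irreducible representation $S$ of dimension $n_d-1$ with image isomorphic to $\Alt(n_d)$ and a one-dimensional representation $\chi$ such that
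$$\dim\Ext^1(k,V\otimes S\otimes\chi)=1.$$
\end{defi}

For a point $P$, let $V_P$ be the representation $\Gamma\to F\to\Sl_3(R)\xrightarrow{P}\Sl_3(k)$.

\begin{prop} \label{prop: marks}
A standard representation $V$ of $\Gamma^\alg_k$ has the mark $d$ if and only if $V\simeq V_P\otimes\chi$ for a one-dimensional representation $\chi$ and a point $P$ that factors through $B_d$. The point $P$ is uniquely determined by $V$.
\end{prop}
\begin{proof}
Let $V$ be standard, let $S$ and $\chi$ be representations of the kind allowed in the definition of the mark $d$, and set $U=V\otimes S\otimes\chi$. We compute $H^1(\Gamma,U)$.

The abelian normal subgroup $M$ acts trivially on $S$, whose image is simple and nonabelian. It acts on $V$ by scalars, because the proper closed normal subgroups of $\Sl_3$ are central. A homomorphism from $M$ to $k^\times$ that is invariant under $\Lambda$ is trivial by Lemma \ref{lemma: module} (iii). So $M$ acts trivially on $V$ and on $\chi$. It follows that
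$$H^1(\Gamma,U)=H^1(\Lambda,U)\oplus\Hom_\Lambda(M,U).$$

By Lemma \ref{lemma: Neumann}, the normal subgroup $N\times\Z$ of $\Lambda$ has virtually abelian image in $\Sl(V)$, so it acts on $V$ by scalars. Hence $F$ has Zariski dense image in $\Sl(V)$. In particular, $V$ is irreducible under $F$ and no twist of its dual embeds in $S$. So $U^F=0$. Therefore $\dim H^1(F,U)=(r-1)\dim U$, and the inflation-restriction sequence gives
$$H^1(\Lambda,U)=H^1(F,U)^{N\times\Z}.$$
As the image of $S$ is simple and nonabelian, $S$ factors through $F$ or through $N$.

Suppose that $S$ factors through $F$. Then $N\times\Z$ acts on $U$ by scalars. So $\Hom_\Lambda(M,U)=0$ by Lemma \ref{lemma: module} (iii), and $H^1(\Lambda,U)$ has dimension $0$ or $(r-1)\dim U$. In neither case is $H^1(\Gamma,U)$ one-dimensional.

Suppose that $S$ factors through $N$. Then $U=U_1\boxtimes U_2$, where $U_1$ is an irreducible representation of $F$ of dimension three and $U_2$ is an irreducible representation of $N\times\Z$ of dimension $n_d-1$. So $U$ is irreducible, and $H^1(F,U)=H^1(F,U_1)\otimes U_2$ has no nonzero invariants under $N\times\Z$. By Lemma \ref{lemma: module},
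$$H^1(\Gamma,U)=\bigoplus_{d'\geq0}\Hom_\Lambda(M_{d'},U).$$
Since $S_{d'}\otimes k$ is irreducible, the group algebra $k[\Lambda]$ acts on $M_{d'}\otimes_\Z k$ through
$$\Mat_3(B_{d'}\otimes_\Z k)\otimes_k\End_k(S_{d'}\otimes k).$$
This is a full matrix algebra over the finitely generated commutative $k$-algebra $B_{d'}\otimes_\Z k$, and $M_{d'}\otimes_\Z k$ is its module of column vectors. Its irreducible quotients are thus the representations
$$U_{d',P}=V_P\boxtimes(S_{d'}\otimes k)\boxtimes\chi_{P(u_{d'})},$$
one for each ring homomorphism $P\colon B_{d'}\to k$. Here $\chi_c$ is the character of $\Z$ sending $1$ to $c$. In each case $\Hom_\Lambda(M_{d'},U_{d',P})$ is one-dimensional. Since $\dim U=3(n_d-1)$, only $d'=d$ can contribute.

We conclude that $H^1(\Gamma,U)$ is one-dimensional if and only if $S$ factors through $N$ and $U\simeq U_{d,P}$ for some $P\colon B_d\to k$. If this holds, restriction to $F$ shows that $V\otimes\chi$ and $V_P$ are isomorphic as representations of $F$. As $N\times\Z$ acts on $V$ by scalars, $V$ is a twist of $V_P$ by a one-dimensional representation. Conversely, if $V$ is such a twist, we can take $S=S_d\otimes k$ and choose $\chi$ so that $U\simeq U_{d,P}$.

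Finally, assume $V_P\simeq V_{P'}\otimes\chi$. The generators of $F$ act unipotently on $V_P$ and $V_{P'}$, so $\chi$ is trivial on $F$. A matrix defining the isomorphism then commutes with all $E_{ij}(1)$ and is scalar. Hence $P$ and $P'$ agree on $Y$, which generates the ring $R$.
\end{proof}

\begin{cor} \label{cor: not isomorphic}
The proalgebraic groups $\Gamma^\alg_k$ and $\Delta^\alg_k$ are not isomorphic.
\end{cor}
\begin{proof}
Let $V$ be a standard representation of $\Gamma^\alg_k$ with the mark $0$. By Proposition \ref{prop: marks}, it is a twist of some $V_P$. By Lemma \ref{lemma: points}, it then also has a mark $d\geq1$.

Now consider the representation $V_{P_0}$ of $\Delta$. Its image contains all elementary matrices with entries in the infinite subring $A$ of $k$, so it is a standard representation of $\Delta^\alg_k$. By Proposition \ref{prop: marks} and Lemma \ref{lemma: points}, it has the mark $0$ and no other mark.
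\end{proof}

We now drop the assumptions on $k$ and collect our results.

\begin{theo} \label{theo: classification}
For an algebraically closed field $k$, the following are equivalent:
\begin{enumerate}
\item Any two finitely generated groups with isomorphic profinite completions have isomorphic proalgebraic completions over $k$.
\item Statement (i) holds for finitely generated residually finite groups.
\item The field $k$ has infinite transcendence degree or is the algebraic closure of a finite field.
\end{enumerate}
\end{theo}
\begin{proof}
Corollary \ref{cor: main} and Example \ref{ex: Fp} show that (iii) implies (i), which clearly implies (ii). By Proposition \ref{prop: profinite} and Corollary \ref{cor: not isomorphic}, (ii) implies (iii).
\end{proof}

\begin{rem}
By Theorem \ref{theo: elementary}, the structures $\R(\Gamma,k)$ and $\R(\Delta,k)$ of this section are elementarily equivalent but not isomorphic. Grothendieck's theorem holds over every field, so $\Gamma$ and $\Delta$ cannot be joined by any zigzag of homomorphisms of finitely generated groups that induce isomorphisms of the profinite completions.
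\end{rem}

\section{Homotopy types}

Because the lifts in Theorem \ref{theo: lift} are functorial, they can be applied degree by degree to simplicial groups. In this section we use this to pass from fundamental groups to homotopy types.

Let $X$ be a simplicial set with one vertex and finitely many simplices in each degree. Every finite connected complex has such a model. Kan's loop group $GX$ is a simplicial group whose terms are free of finite rank. Completing each term, we obtain a simplicial profinite group $\widehat{GX}$ and a simplicial proalgebraic group $(GX)^\alg_k$. The first is a model for the profinite homotopy type of $X$ (\cite{Qui69}, \cite{Qck12}). In characteristic zero, the second is the proalgebraic homotopy type of \cite{Pri08}, where it is compared with the schematic homotopy type of \cite{Toe06}.

Two simplicial profinite groups are \emph{weakly equivalent} if they are joined by a zigzag of continuous homomorphisms that induce isomorphisms on all homotopy groups. A \emph{simplicial homotopy} between two maps $H\to H'$ of simplicial objects in a category is a family of morphisms $H_n\to H'_n$, indexed by the $n$-simplices of $\Delta[1]$, that is compatible with the simplicial operators and restricts to the two maps at the two vertices. Simplicial homotopies are thus preserved by every functor.

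\begin{lemma} \label{lemma: homotopy}
Let $X$ and $Y$ be simplicial sets as above. If $\widehat{GX}$ and $\widehat{GY}$ are weakly equivalent, then they are simplicially homotopy equivalent.
\end{lemma}
\begin{proof}
Let $H$ be a simplicial profinite group. Continuous maps $\widehat{GX}\to H$ correspond bijectively to maps $GX\to H$ of simplicial groups, and the same holds for simplicial homotopies. In the simplicial model category of simplicial groups, $GX$ is cofibrant and every object is fibrant (\cite[Chapter V]{GJ99}). So simplicial homotopy is an equivalence relation on these maps, and the functor $H\mapsto[\widehat{GX},H]$ of homotopy classes turns weak equivalences into bijections. The same applies to $Y$.

The given zigzag therefore induces bijections
$$z_X\colon[\widehat{GX},\widehat{GX}]\to[\widehat{GX},\widehat{GY}]\quad\text{and}\quad z_Y\colon[\widehat{GY},\widehat{GX}]\to[\widehat{GY},\widehat{GY}],$$
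and these commute with precomposition. Let $f=z_X(\id)$ and $g=z_Y^{-1}(\id)$. Then $fg=z_Y(g)=\id$. Also $z_X(gf)=z_Y(g)f=f=z_X(\id)$, so $gf=\id$.
\end{proof}

\begin{theo}
Let $k$ be an algebraically closed field of infinite transcendence degree, and let $X$ and $Y$ be simplicial sets with one vertex and finitely many simplices in each degree. If $\widehat{GX}$ and $\widehat{GY}$ are weakly equivalent, then $(GX)^\alg_k$ and $(GY)^\alg_k$ are simplicially homotopy equivalent.
\end{theo}
\begin{proof}
By Lemma \ref{lemma: homotopy}, there are maps $f\colon\widehat{GX}\to\widehat{GY}$ and $g\colon\widehat{GY}\to\widehat{GX}$ together with simplicial homotopies from $gf$ and $fg$ to the identities. Let $\mathcal{C}$ be the category whose objects are the terms of $GX$ and $GY$ and whose morphisms are generated by the simplicial operators and the components of $f$, of $g$ and of the two homotopies. It is countable, so Theorem \ref{theo: lift} applies. By part (ii) of that theorem, the simplicial operators are lifted to those of $(GX)^\alg_k$ and $(GY)^\alg_k$. By part (i), all identities between the morphisms of $\mathcal{C}$ remain valid for the lifts. Thus $f^\alg$ and $g^\alg$ are mutually inverse simplicial homotopy equivalences.
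\end{proof}

\end{document}
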